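\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zt}{\widetilde{\mathbb{Z}}^{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Arm}{\operatorname{Arm}}

\begin{document}

\title[Loop clusters and the Alexander--Orbach conjecture]{From the free field to the failure of the Alexander--Orbach conjecture below dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 60K37, 60G60, 82B43}
\keywords{Gaussian free field, loop soup, metric graph, incipient infinite cluster, chemical distance, spectral dimension}

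\begin{abstract}
By a theorem of Lupu, the clusters of the loop soup of parameter $\frac12$ on the metric graph of $\Z^d$ are the sign clusters of the Gaussian free field. They form a critical percolation model. Ganguly and Nam showed that in high dimension its incipient infinite cluster has spectral dimension $\frac43$, the value predicted by Alexander and Orbach. We prove that the prediction is false for $d=3,4,5$: almost surely the return probability of the random walk is smaller than $n^{-2/3}$ by a power of $n$. This follows from a bound on the chemical distance. Two points at distance $r$, conditioned to lie in the same cluster, are with high probability joined inside it by a path of length at most $r^{(d+2)/4-\kappa}$, where $\kappa>0$. In dimension three this exponent is strictly smaller than $\frac54$.
\end{abstract}

\maketitle

\section{Introduction}
\label{SecIntro}

We begin with the model and with what is known about it. We then give the results and the plan of their proofs.

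Let $d\geq3$. The metric graph $\Zt\subset\mathbb{R}^d$ is the union of the unit segments that join neighbouring vertices of $\Z^d$. We write $dx$ for its length measure and $|\cdot|$ for the supremum norm. $(B_u)_{u\geq0}$ is the Brownian motion on $\Zt$, with generator $d^2/dx^2$ inside the edges. $P_x$ is its law when started from $x$, and $G$ is its Green's function. The Gaussian free field $(\phi_x)_{x\in\Zt}$ is the continuous centred Gaussian field with covariance $G$. Its sign clusters are the connected components of $\{\phi\neq0\}$. We write $x\leftrightarrow y$ if $x$ and $y$ are in the same sign cluster, and $\CC$ for the sign cluster of $0$. The chemical distance $D(x)$ is the length of the shortest path from $0$ to $x$ in $\CC$, with $D(x)=+\infty$ if $x\notin\CC$. Throughout,
\[
\nu:=d-2,\qquad a:=\frac{d+2}{4},\qquad\text{so that}\qquad 2a=d-\frac\nu2=2+\frac\nu2 .
\]

In \cite{Lupu} Lupu showed that $\frac12\phi^2$ is the occupation field of the Poisson ensemble of loops of parameter $\frac12$ on $\Zt$, and that the loop clusters are the sign clusters. He also showed that they are all bounded, and that for $y\in\Z^d$
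\begin{equation}
\label{EqArcsin}
\PP(0\leftrightarrow y)=\frac2\pi\arcsin\frac{G(0,y)}{G(0,0)} .
\end{equation}
The Euclidean geometry of these critical clusters is now well understood. For $d\in\{3,4,5\}$ a cluster of diameter $r$ typically has volume of order $r^{2a}$ (\cite{CDIIC}, \cite{DPRVolume}), and the clusters have a conformally invariant scaling limit (\cite{CDScaling}). The only estimate from this theory that we need is due to Cai and Ding (\cite{CDArm}, Theorem 1.2; see also \cite{DPRArm}). For $d\in\{3,4,5\}$ and integers $1\leq n<N$,
\begin{equation}
\label{EqCrossing}
\PP\big(\text{a sign cluster meets both }\{|x|\leq n\}\text{ and }\{|x|=N\}\big)\leq C\Big(\frac nN\Big)^{\nu/2}.
\end{equation}

Call an edge of $\Z^d$ open if $\phi$ has no zero on it. As $y\to\infty$, the law of the open edges under $\PP(\,\cdot\,|\,0\leftrightarrow y)$ converges (\cite{CDIIC}, \cite{Werner}). Under the limit law the open cluster of $0$ is an infinite subgraph of $\Z^d$, the incipient infinite cluster (IIC). Let $p_n(x,y)$ be the transition probabilities of the simple random walk on it.

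Alexander and Orbach \cite{AO} conjectured that critical percolation clusters have spectral dimension $\frac43$ in every dimension, that is to say $p_{2n}(0,0)=n^{-2/3+o(1)}$. In high dimension this was proved by Kozma and Nachmias \cite{KN} for Bernoulli percolation and by Ganguly and Nam \cite{GN} for the present model. Below dimension six the conjecture has long been expected to fail. J\'arai and Nachmias \cite{JN} ruled out mean-field behaviour for the trace of oriented critical branching random walk in low dimension. For critical percolation on the triangular lattice the spectral dimension is known to exist (\cite{DMMY}). We know of no nearest-neighbour percolation model on $\Z^3$, $\Z^4$ or $\Z^5$ for which the conjecture had been decided. Our main result is the following.

\begin{thm}
\label{ThmAO}
Let $d\in\{3,4,5\}$. There is $\kappa>0$ such that, for almost every realization of the IIC,
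\[
p_{2n}(0,0)\leq n^{-2/3-\kappa}\qquad\text{for all $n$ large enough.}
\]
In particular the Alexander--Orbach conjecture fails in these dimensions.
\end{thm}

In Section \ref{SecWalk} we will deduce it from the growth of the intrinsic balls, which in high dimension is quadratic. Let $V(s)$ be the number of vertices $x$ with $D(x)\leq s$.

\begin{thm}
\label{ThmVolume}
Let $d\in\{3,4,5\}$. There is $\kappa>0$ such that on the IIC, almost surely, $V(s)\geq s^{2+\kappa}$ for all $s$ large enough.
\end{thm}

The source of both theorems is a bound on the length of geodesics. Given $0\leftrightarrow y$, the cluster contains a random walk path from $0$ to $y$ (\cite{Werner}), so that $D(y)$ is at most of order $|y|^2$. In Section \ref{SecChemical} we will show that the exponent is strictly less than half the dimension of the cluster.

\begin{thm}
\label{ThmChemical}
Let $d\in\{3,4,5\}$. There are $\kappa>0$ and $C$ such that for all $y\in\Z^d\setminus\{0\}$,
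\[
\PP\big(D(y)>|y|^{\frac{d+2}{4}-\kappa}\,\big|\,0\leftrightarrow y\big)\leq C|y|^{-\kappa}.
\]
\end{thm}

The exponent is thus below $\frac54$, $\frac32$ and $\frac74$ in dimensions $3$, $4$ and $5$. The same bound holds for the effective resistance, which never exceeds the distance. The value of $\kappa$ differs from one theorem to another and is not explicit. We do not prove that the spectral dimension exists as a limit.

Section \ref{SecTilt} collects consequences of Dynkin's isomorphism and of \eqref{EqCrossing}. In Section \ref{SecExplore} we will explore $\CC$ in the order of increasing chemical distance. Let $h_x$ be the harmonic measure, seen from $y$, of the point $x$ at the moment when it is reached. The mean of $D(y)$ is expressed through $\int_\CC h_x\phi_x\,dx$, whereas $\int_\CC h_x^2\,dx$ is a decrement of the Green's function and obeys deterministic bounds. The Cauchy--Schwarz inequality then gives the exponent $a$, which corresponds exactly to the Alexander--Orbach value. The exploration martingale comes from Lupu and Werner \cite{LW} and Ding and Wirth \cite{DW}. Ding and Wirth already combined it with the Cauchy--Schwarz inequality to bound chemical distances in dimension two.

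In Section \ref{SecUnbalanced} we will show that this inequality loses a power. The mass of the cluster in a cube can concentrate in a small subcube, while the measure $h_x^2\,dx$ seldom does. This discrepancy occurs at a positive fraction of the scales, and each occurrence gains a constant factor. The way of multiplying such gains along a tree of cubes is borrowed from Bourgain's work on harmonic measure \cite{Bourgain}.

From now on $d\in\{3,4,5\}$. The restriction $d\leq5$ enters only through \eqref{EqCrossing}. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$.

\section{Tilted measures and first estimates}
\label{SecTilt}

Given $x\in\Zt$, let $[x]$ be the vertex whose coordinates are the integer parts of those of $x$. The box $\Lambda(x,t)$ is the set of $w\in\Zt$ with $|w-[x]|\leq\lceil t\rceil$. We write $\Lambda^\circ(x,t)$ for the set where the inequality is strict, and $\partial\Lambda(x,t)$ for the set of vertices where it is an equality. $\Arm(x,t)$ is the event that the sign cluster of $x$ meets $\partial\Lambda(x,t)$.

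For a closed set $F$, let $T_F$ be its hitting time by $B$, let $G_F$ be the Green's function of $B$ killed at $T_F$, and let $H_F(x,v):=P_x(T_F<\infty,B_{T_F}=v)$. If $f$ vanishes on $F$ and $v\in\partial F$, then $\partial f(v)$ is the sum of the slopes of $f$ at $v$ in the directions that leave $F$. For $x\notin F$,
\begin{equation}
\label{EqFlux}
H_F(x,v)=\partial\big[G_F(\cdot,x)\big](v).
\end{equation}
We will freely use the following facts, which pass from $\Z^d$ (\cite{LL}) to $\Zt$ by interpolation:
\begin{itemize}
\item $G(x,y)$ is comparable to $(1+|x-y|)^{-\nu}$;
\item for $t\geq8$ and $x,y\in\Lambda(z,3t/4)$, so is the Green's function of $B$ killed on leaving $\Lambda^\circ(z,t)$;
\item for $t\geq8$, the values on $\Lambda(z,3t/4)$ of a non-negative harmonic function on $\Lambda^\circ(z,t)$ are comparable (Harnack's inequality).
\end{itemize}

Conditional on $|\phi|$, the signs of the clusters are independent and uniform (\cite{Lupu}, Lemma 3.2). Hence, for $v,w\in\Zt$,
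\[
d\QQ_{v,w}:=\frac{\phi_v\phi_w1_{v\leftrightarrow w}}{G(v,w)}\,d\PP
\]
is a probability measure. The indicator can be dropped when one integrates a function of $|\phi|$. We set $\QQ_w:=\QQ_{0,w}$, and denote expectations by the same symbol. By Gaussian regression, $|\phi_w|$ has under $\QQ_{v,w}$ a density proportional to $s^2e^{-s^2/(2G(w,w))}$, and similarly for $|\phi_v|$. In particular it has Gaussian tails, and $\QQ_{v,w}[(\phi_v\phi_w)^{-5/4}]\leq C$. H\"older's inequality and \eqref{EqArcsin} give, for every event $E$, every $w\in\Zt$ and every $y\in\Z^d$,
\begin{equation}
\label{EqCompare}
\QQ_w(E)\leq C(1+|w|)^{\nu}\,\PP(E)^{1/2},
\qquad
\PP(E\,|\,0\leftrightarrow y)\leq C\,\QQ_y(E)^{1/5}.
\end{equation}

We write $\widehat\gamma$ for the field of local times of a path $\gamma$. Let $W_{v,w}$ be the measure on paths from $v$ to $w$ obtained by integrating the law of $(B_{u'})_{0\leq u'\leq u}$ under $P_v$ against the local time at $w$ in the variable $u$. Its total mass is $G(v,w)$. For $W_{v,w}$-almost every $\gamma$, the set $\{\widehat\gamma>0\}$ is a connected subset of the range of $\gamma$ which contains $v$, $w$ and all the vertices visited by $\gamma$. Let $\varphi$ be a free field independent of all the paths considered, and
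\[
\psi^\gamma:=\sqrt{\varphi^2+2\widehat\gamma}.
\]
Dynkin's isomorphism (\cite{MR}, Section 8.1) then reads as follows; see also \cite{Werner}.
\begin{equation}
\label{EqDynkin}
\text{If $\gamma$ has law $\frac{W_{v,w}}{G(v,w)}$, then $\psi^\gamma$ has the law of $|\phi|$ under $\QQ_{v,w}$.}
\end{equation}

\begin{lemma}
\label{LemArm}
For all $v,w\in\Zt$ and $R\geq1$,
\[
\QQ_{v,w}(\Arm(v,R))\leq C\Big(\frac{1+|v-w|}{R}\Big)^{\nu/2},
\qquad
\EE\big[|\phi_v|;\Arm(v,R)\big]\leq CR^{-\nu/2}.
\]
\end{lemma}

\begin{proof}
We use \eqref{EqDynkin}. Let $r=1+|v-w|$ and $j\geq2$. By the Markov property, $\gamma$ meets $\partial\Lambda(v,2^jr)$ with probability at most $C(2^jr)^{-\nu}/G(v,w)\leq C2^{-j\nu}$. If it does not, and if $2^jr<R$, an arm for $\psi^\gamma$ requires a sign cluster of $\varphi$ that joins $\Lambda(v,2^jr)$ to $\partial\Lambda(v,R)$. We decompose according to the smallest $j$ for which $\gamma$ avoids $\partial\Lambda(v,2^jr)$. By \eqref{EqCrossing} the probability of an arm is at most $C\sum_j2^{-j\nu}(2^jr/R)^{\nu/2}$, which is the first bound.

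For $w=v$ this reads $\EE[\phi_v^2;\Arm(v,R)]\leq CR^{-\nu/2}$. The second bound follows from it, from \eqref{EqCrossing} and from $|\phi_v|\leq1+\phi_v^2$.
\end{proof}

Next we attach to $\varphi$ an ordinary Brownian path. Let $v\in\Z^d$, let $t\geq20$ be an integer and let $f\geq0$ be a continuous function. We denote by $m_{v,t}(f)$ the integral of $f$ over those points of $\Lambda(v,t)\setminus\Lambda(v,t/2)$ that are connected to $v$ inside $\Lambda(v,t)\cap\{f>0\}$. A set of non-negative functions is decreasing if it is stable under passing to smaller ones.

\begin{lemma}
\label{LemRoot}
Let $\Gamma$ be a Brownian path started from $v$ and stopped on $\partial\Lambda(v,t)$. For every measurable decreasing set $\mathcal B$,
\begin{equation}
\label{EqRoot}
\PP(\psi^\Gamma\in\mathcal B)^2\leq Ct^{-2}\,\EE\big[|\phi_v|\,m_{v,t}(|\phi|);\,|\phi|\in\mathcal B\big].
\end{equation}
In particular, for all $\varepsilon>0$,
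\begin{equation}
\label{EqLight}
\PP\big(m_{v,t}(\psi^\Gamma)\leq\varepsilon t^{2a}\big)\leq C\sqrt\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
Let $A=\Lambda(v,t)\setminus\Lambda(v,t/2)$ and let $\sigma$ be the time spent by $\Gamma$ in $A$. If $\psi^\Gamma\in\mathcal B$, then $\psi^\gamma\in\mathcal B$ for every initial segment $\gamma$ of $\Gamma$. These segments stay in $\Lambda(v,t)$. Integrating over the segments that end in $A$, we get
\[
\EE[\sigma;\psi^\Gamma\in\mathcal B]\leq\int_Adw\int W_{v,w}(d\gamma)\,
\PP\big(\psi^\gamma\in\mathcal B,\ \text{$v,w$ connected in }\Lambda(v,t)\cap\{\psi^\gamma>0\}\big).
\]
By \eqref{EqDynkin} the right-hand side is the expectation in \eqref{EqRoot}.

After hitting $\partial\Lambda(v,3t/4)$ the path must move by at least $t/5$ to leave $A$. Its coordinates are martingales whose brackets grow at rate at most $2$. So $\PP(\sigma\leq u)\leq Ce^{-ct^2/u}$ and $\EE[1/\sigma]\leq Ct^{-2}$. The Cauchy--Schwarz inequality gives \eqref{EqRoot}.

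For \eqref{EqLight} take $\mathcal B=\{m_{v,t}\leq\varepsilon t^{2a}\}$. Since $m_{v,t}(|\phi|)$ vanishes outside $\Arm(v,t/2)$, Lemma \ref{LemArm} bounds the expectation in \eqref{EqRoot} by $C\varepsilon t^{2a-\nu/2}=C\varepsilon t^2$.
\end{proof}

Finally we will need to decouple concentric annuli.

\begin{lemma}
\label{LemDecouple}
Let $L$ be large enough and $x\in\Zt$. For even $k\geq2$, let $E_k$ be an event that depends only on the field in $\Lambda(x,2L^k)\setminus\Lambda(x,L^{k-1}/100)$, with $\PP(E_k)\leq\eta\leq1$. Then, for all $n$ and $\delta>0$,
\[
\PP\big(E_k\text{ occurs for at least $\delta n$ even }k\in[2,n]\big)\leq2^n\eta^{\delta n/2}.
\]
\end{lemma}

\begin{proof}
Let $t'\geq2t\geq2$. Let $\Pi$ and $\Pi'$ be the orthogonal projections on the Gaussian spaces spanned by the field in $\Lambda(x,t)$ and outside $\Lambda^\circ(x,t')$. By the Markov property they are given by hitting distributions. Thus $\Pi\Pi'\Pi$ takes its values in the span of $(\phi_v)_{v\in\partial\Lambda(x,t)}$. It acts there by a non-negative matrix whose row sums are at most $C(t/t')^\nu$, which bounds the probability of going from $\partial\Lambda(x,t')$ to $\Lambda(x,t)$. Since it is self-adjoint, its norm obeys the same bound. So the maximal correlation between the two spaces is at most $C(t/t')^{\nu/2}$.

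For $L$ large it follows that $\operatorname{Var}(\sum Z_k)\leq2\sum\operatorname{Var}(Z_k)$ whenever $Z_k$ is a linear functional of the field in the $k$-th annulus. Theorem 1 of Chen, Dafnis and Paouris \cite{CDP} states that jointly Gaussian vectors $Y_k$ whose linear functionals have this property satisfy $\EE\prod f_k(Y_k)\leq\prod\EE[f_k(Y_k)^2]^{1/2}$ for all $f_k\geq0$. By approximation, $\PP(\bigcap_{k\in J}E_k)\leq\eta^{|J|/2}$ for every set $J$ of even integers in $[2,n]$. It remains to sum over $J$.
\end{proof}

\section{Exploration by the chemical distance}
\label{SecExplore}

In this section and the next two we condition on $\phi_0>0$. This does not change the law of $|\phi|$ under $\PP$ or $\QQ_w$.

Let $K_s$ be the closure of $\{D\leq s\}$, and let $\FF_s$ be generated by $K_s$ and the restriction of $\phi$ to $K_s$. The boundary of $K_s$ is finite. It consists of zeros of $\phi$ and of points where $D=s$, which we call the tips. Since $\Z^d$ is bipartite, two tips never meet inside an edge. We write $G_s$ and $H_s$ for $G_{K_s}$ and $H_{K_s}$.

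By the strong Markov property (\cite{Lupu}, Section 3), conditional on $\FF_s$ the field outside $K_s$ is Gaussian with covariance $G_s$ and with mean
\begin{equation}
\label{EqMart}
X_s(y):=\EE[\phi_y\,|\,\FF_s]=\sum_{x:\,D(x)=s}H_s(y,x)\phi_x,\qquad y\notin K_s .
\end{equation}
The martingale $s\mapsto X_s(y)$ is non-negative and continuous, and $s\mapsto G_s(y,y)$ is continuous (\cite{LW}, \cite{DW}). As $\CC$ is bounded, the terminal value of $X(y)$ is $\phi_y1_{y\in\CC}$. So the density of $\QQ_y$ on $\FF_s$ is $\phi_0X_s(y)/G(0,y)$. We will apply these facts at the first time $K_s$ meets a given box. This time is an integer when it is finite.

Given $y\neq0$ and $x\in\CC$, we set
\[
h_x(y):=H_{D(x)}(y,x),\qquad q_y(dx):=h_x(y)^21_{x\in\CC}\,dx,\qquad\mu(dx):=\phi_x1_{x\in\CC}\,dx .
\]
All three are functions of $|\phi|$. Note that $h_x(y)\leq G(x,y)/G(x,x)\leq CG(x,y)$.

\begin{proposition}
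\label{PropMean}
Let $\rho_R$ be the first time $K_s$ meets $\partial\Lambda(0,R)$. Then
\[
G(0,y)\,\QQ_y[D(y)\wedge\rho_R]\leq\EE\Big[\phi_0\int_{\CC\cap\Lambda(0,R)}h_x(y)\phi_x\,dx\Big].
\]
\end{proposition}

\begin{proof}
The event $\{s<D(y)\wedge\rho_R\}$ belongs to $\FF_s$. So the left-hand side equals
\[
\int_0^\infty\EE\big[\phi_0X_s(y);\,s<D(y)\wedge\rho_R\big]\,ds .
\]
Insert \eqref{EqMart}. The tips move at unit speed and sweep $\CC$ exactly once, and they stay in $\Lambda(0,R)$ up to time $\rho_R$.
\end{proof}

\begin{lemma}
\label{LemHadamard}
Let $y\neq0$.
\begin{itemize}
\item[(i)] The bracket of $X(y)$ at time $s$ is $q_y(K_s)$.
\item[(ii)] If $A$ is a union of closed edges and $y\notin A$, then for all $s\geq0$,
\[
q_y(A\setminus K_s)\leq P_y(T_A<T_{K_s})\,\sup_AG_s(\cdot,y).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be either $\emptyset$ or $A$, and let $F_u=K_u\cup F$. Except at finitely many times $u$, each tip $v$ is inside an edge and moves to a point $v_\varepsilon$ at distance $\varepsilon$ in a short time $\varepsilon$. If $y\notin F_u$, then by the Markov property and \eqref{EqFlux},
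\[
G_{F_u}(y,y)-G_{F_{u+\varepsilon}}(y,y)=\sum_vH_{F_{u+\varepsilon}}(y,v_\varepsilon)\,G_{F_u}(v_\varepsilon,y)
=\varepsilon\sum_vH_{F_{u+\varepsilon}}(y,v_\varepsilon)\,H_{F_u}(y,v),
\]
where the sums are over the tips outside $F$. We obtain Hadamard's formula: for almost every $u$,
\[
-\frac d{du}G_{F_u}(y,y)=\sum_{v\notin F,\ D(v)=u}H_{F_u}(y,v)^2 .
\]
For $F=\emptyset$ it gives $q_y(K_s)=G_0(y,y)-G_s(y,y)$. Since $X_s(y)^2+G_s(y,y)=\EE[\phi_y^2\,|\,\FF_s]$ is a martingale, (i) follows.

Let $f(u)=G_u(y,y)-G_{K_u\cup A}(y,y)\geq0$. At the tips outside $A$ we have $H_{K_u\cup A}\leq H_u$. So $-f'(u)$ is at least the sum of $H_u(y,v)^2$ over the tips in $A$. Hence
\[
q_y(A\setminus K_s)\leq f(s)=\sum_{z\in A}H_{K_s\cup A}(y,z)\,G_s(z,y),
\]
which implies (ii).
\end{proof}

The next lemma bounds the probability of reaching a box, whatever the past of the exploration. The idea of first revealing the negative clusters is taken from Cai and Ding (\cite{CDArm}, \cite{CDQuasi}).

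We will use the following formula of Lupu and Werner \cite{LW}. Let $K$ and $K'$ be disjoint compact sets with finite boundaries. Consider the free field outside $K\cup K'$ with boundary values $g\geq0$ on $\partial K$ and $g'\geq0$ on $\partial K'$. Let $U$ be the harmonic function equal to $g'$ on $\partial K'$ and to $0$ on $K$ and at infinity. Then a path on which the field is positive joins $K$ to $K'$ with probability
\begin{equation}
\label{EqLW}
1-\exp\Big(-2\sum_{v\in\partial K}g(v)\,\partial U(v)\Big).
\end{equation}

\begin{lemma}
\label{LemReach}
Let $x\in\Zt$, $s\geq0$, and let $t\geq1$ be an integer. On the event $K_s\cap\Lambda^\circ(x,8t)=\emptyset$,
\[
\PP\big(\CC\cap\Lambda(x,t)\neq\emptyset\,\big|\,\FF_s\big)\leq Ct^{\nu/2}X_s(x).
\]
\end{lemma}

\begin{proof}
In this proof everything is conditional on $\FF_s$. Let $A=\Lambda(x,t)$ and $A'=\Lambda(x,2t)$. Let $K'$ be the union of $A$ and of the closures of the negative clusters that meet $A$. Almost surely $K'$ is compact, connected and disjoint from $K_s$. The strong Markov property applies to it. The field is non-negative on $\partial K'$ and vanishes on $\partial K'\setminus A$.

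Define $U$ as above, with $K=K_s$ and $g'=\phi$, and extend it by $0$ to $K'\setminus A$. By \eqref{EqLW} the probability to be bounded is at most $2\sum_{v\in\partial K_s}\phi_v\,\EE[\partial U(v)]$. A path from outside $A'$ must cross $\partial A'$ to reach $A$. Thus
\[
U(w)\leq\sum_{z\in\partial A'}H_{K_s\cup A'}(w,z)\,U(z),\qquad w\notin A' .
\]
The total mass of $H_{K_s\cup A'}(w,\cdot)$ on $\partial A'$ is at most $Ct^\nu G_s(w,x)$, because $G_s(\cdot,x)\geq ct^{-\nu}$ on $A'$. Taking slopes at $v$ and using \eqref{EqFlux} and \eqref{EqMart}, we get
\[
\PP(\CC\cap A\neq\emptyset)\leq Ct^\nu X_s(x)\max_{z\in\partial A'}\EE[U(z)].
\]

For $z\notin K'$, $U(z)$ is at most the mean of $\phi_z$ given $K'$ and the field on it. Therefore
\[
\EE[U(z)]\leq\EE[\phi_z;z\notin K']=X_s(z)+\EE[|\phi_z|;z\in K'].
\]
By Harnack's inequality $X_s(z)\leq CX_s(x)$. If $z\in K'$, then $z$ has a negative arm of length $t$. The expectation of $|\phi_z|$ on the latter event can only increase if we replace the boundary values on $K_s$ by $0$. The absolute value of the resulting field is dominated by that of the field on $\Zt$, since one obtains it by discarding the loops that meet $K_s$. By Lemma \ref{LemArm}, $\EE[|\phi_z|;z\in K']\leq Ct^{-\nu/2}$.

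With $\xi=t^{\nu/2}X_s(x)$, the probability is thus at most $\min(1,C(\xi+\xi^2))\leq2C\xi$.
\end{proof}

\section{Unbalanced cubes}
\label{SecUnbalanced}

Let $L$ be a large even square integer, to be fixed below. A cube of generation $k\geq0$ is a set $\Zt\cap(z+[0,L^k)^d)$ with $z\in L^k\Z^d$. Its children are the cubes of generation $k-1$ that it contains. $Q_k(x)$ is the cube of generation $k$ that contains $x$.

In this section we fix a point $y\neq0$ and a cube $Q$ of generation $n$ and side $\ell=L^n$, such that
\begin{equation}
\label{EqPosition}
\operatorname{dist}(Q,\{0,y\})\geq20\ell,\qquad\operatorname{dist}(Q,0)\leq\ell^2 .
\end{equation}
We say that a cube $Q'\subseteq Q$ is \emph{unbalanced} if it has a child $Q''$ with
\[
\mu(Q'')\geq\tfrac34\mu(Q'),\qquad q_y(Q'')\leq\tfrac14q_y(Q').
\]
Let $N(x)$ be the number of unbalanced cubes in $Q$ that contain $x$.

\begin{proposition}
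\label{PropUnbalanced}
There are $L$ and $\beta>0$, depending only on $d$, such that
\[
\int_Q\QQ_x\big(N(x)<\beta n\big)\,dx\leq Ce^{-cn}\ell^d .
\]
\end{proposition}

Fix $x\in Q$. Let $\delta=4^{-d}/24$ and let $I$ be the set of even integers in $[2,n]$. For $k\in I$ we set
\[
l_k=L^{k-1},\qquad t_k=L^{k-1/2},\qquad u_k=L^{-(k-1/4)\nu}.
\]
Let $\tau_k$ be the first time $K_s$ meets $\Lambda(x,t_k)$, and
\[
\mathsf A_k:=\{\tau_k<\infty,\ q_x(K_{\tau_k})\geq u_k\}.
\]
This event depends only on $|\phi|$ outside $\Lambda^\circ(x,t_k)$. It concerns the harmonic measure seen from $x$. We first show that it prevents $q_y$ from concentrating near $x$, and then that it is frequent. In these two lemmas the constants $c$ and $C$ do not depend on $L$.

\begin{lemma}
\label{LemSpread}
Let $L$ be large enough. If $\Lambda(x,L^k/5)\subseteq Q_k(x)$ and $\mathsf A_k$ occurs, then $q_y(Q_{k-1}(x))\leq\frac14q_y(Q_k(x))$.
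\end{lemma}

\begin{proof}
Write $t=t_k$, $\tau=\tau_k$ and $g=G_\tau(x,y)$. For $s\leq\tau$ the function $G_s(\cdot,y)$ is harmonic in $\Lambda^\circ(x,t)$, and its value at $x$ is at least $g$.

The box $A=\Lambda(x,l_k)$ contains $Q_{k-1}(x)$. On $A$ we have $G_\tau(\cdot,y)\leq Cg$ and $G_\tau(\cdot,x)\geq cl_k^{-\nu}$. The second bound gives $P_y(T_A<T_{K_\tau})\leq Cl_k^\nu g$. By Lemma \ref{LemHadamard} (ii),
\begin{equation}
\label{EqUpper}
q_y(Q_{k-1}(x))\leq CL^{(k-1)\nu}g^2 .
\end{equation}

Now let $s\leq\tau$ and $w\notin\Lambda(x,t/2)$. Let $\pi$ be the probability that $B$, started from $w$, hits $\Lambda(x,t/2)$ before $K_s$. Then $G_s(w,y)\geq cg\pi$ by Harnack's inequality, and $G_s(w,x)\leq Ct^{-\nu}\pi$. So $G_s(w,y)\geq ct^\nu g\,G_s(w,x)$. Taking slopes at the tips, we get $h_v(y)\geq ct^\nu g\,h_v(x)$ for almost every $v\in K_\tau$. Therefore
\[
q_y(Q_k(x))\geq ct^{2\nu}g^2\,q_x(Q_k(x)\cap K_\tau).
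\]
By Lemma \ref{LemHadamard} (ii), the complement of $\Lambda^\circ(x,L^k/5)$ has $q_x$-mass at most $CL^{-k\nu}$. This is less than $u_k/2$ for $L$ large. So on $\mathsf A_k$,
\[
q_y(Q_k(x))\geq ct^{2\nu}u_kg^2=cL^{(k-3/4)\nu}g^2 .
\]
For $L$ large this is at least four times the bound in \eqref{EqUpper}.
\end{proof}

\begin{lemma}
\label{LemFrequent}
For $L$ large enough,
\[
\QQ_x\big(\mathsf A_k\text{ fails for at least $2\delta n$ values of }k\in I\big)\leq Ce^{-n}.
\]
\end{lemma}

\begin{proof}
Under $\QQ_x$ all the $\tau_k$ are finite. Let
\[
\mathsf U_k:=\{\tau_k<\infty,\ X_{\tau_k}(x)\leq L^{\nu/16}\sqrt{u_k}\},
\]
and note that $L^{\nu/16}\sqrt{u_k}=L^{-\nu/16}t_k^{-\nu/2}$. Let $\tau=\tau_{k+2}$, or $\tau=0$ if $k=\max I$. By Lemma \ref{LemReach},
\[
\QQ_x(\mathsf U_k\,|\,\FF_\tau)=\frac{\EE[X_{\tau_k}(x)1_{\mathsf U_k}\,|\,\FF_\tau]}{X_\tau(x)}
\leq L^{-\nu/16}\,\frac{\PP(\tau_k<\infty\,|\,\FF_\tau)}{t_k^{\nu/2}X_\tau(x)}\leq CL^{-\nu/16}.
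\]
Since $\mathsf U_k\in\FF_{\tau_k}$, at least $\delta n$ of these events occur with $\QQ_x$-probability at most $2^n(CL^{-\nu/16})^{\delta n}$. This is less than $e^{-n}$ for $L$ large.

Let $E$ be the event that for at least $\delta n$ values of $k\in I$, $\tau_k$ is finite and neither $\mathsf A_k$ nor $\mathsf U_k$ occurs. We estimate it under $\PP$. By Lemma \ref{LemHadamard} (i), $X_s(x)=X_0(x)+Z_{q_x(K_s)}$, where $Z$ is a standard Brownian motion on an enlarged space. Outside an event of probability $Ce^{-c\ell}$,
\[
X_0(x)\leq C\phi_0\ell^{-\nu}\leq\ell^{-\nu/2}\leq\sqrt{u_k}\qquad\text{for all }k\in I.
\]
Then each $k$ counted in $E$ satisfies $Z^*_k:=u_k^{-1/2}\max_{u\leq u_k}|Z_u|\geq L^{\nu/16}-1$.

Let $\zeta_k=u_k^{-1/2}\max_{u_{k+2}\leq u\leq u_k}|Z_u-Z_{u_{k+2}}|$, where $u_{k+2}$ is replaced by $0$ if $k=\max I$. The $\zeta_k$ are independent and $\EE[e^{\zeta_k}]\leq C$. Moreover $Z_k^*\leq\sum_{j\geq k}\zeta_j\sqrt{u_j/u_k}$, so that $\sum Z^*_k\leq2\sum\zeta_k$. For $L$ large we get
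\[
\PP(E)\leq Ce^{-c\ell}+C^n\exp\big(-\delta n(L^{\nu/16}-1)/2\big)\leq C\ell^{-14}.
\]
By \eqref{EqCompare} and \eqref{EqPosition}, $\QQ_x(E)\leq C\ell^{2\nu-7}\leq Ce^{-n}$.
\end{proof}

We now fix $L$ large enough for Lemmas \ref{LemDecouple}, \ref{LemSpread} and \ref{LemFrequent}, and turn to the mass $\mu$. Let
\[
Y_k:=\int_{\Lambda(x,L^k)\setminus\Lambda(x,l_k/5)}|\phi_w|\,1_{\Arm(w,l_k/20)}\,dw .
\]
It depends only on $|\phi|$ in $\Lambda(x,2L^k)\setminus\Lambda(x,l_k/10)$. Every point of $\CC\cap Q$ has the required arm, because $0$ is far from $Q$. So
\begin{equation}
\label{EqOuter}
\mu(Q_k(x)\setminus Q_{k-1}(x))\leq Y_k\qquad\text{if }\Lambda(x,l_k/5)\subseteq Q_{k-1}(x).
\end{equation}

\begin{lemma}
\label{LemOuter}
There is a constant $b$ such that
\[
\QQ_x\big(Y_k>b\,l_k^{2a}\text{ for at least $\delta n$ values of }k\in I\big)\leq Ce^{-n}.
\]
\end{lemma}

\begin{proof}
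By Lemma \ref{LemArm}, $\EE[Y_k]\leq Cl_k^{2a}$. By Markov's inequality and Lemma \ref{LemDecouple}, the event has $\PP$-probability at most $2^n(C/b)^{\delta n/2}$. This is less than $\ell^{-14}$ for $b$ large. We conclude with \eqref{EqCompare} and \eqref{EqPosition}.
\end{proof}

To create a large mass near $x$ we will use the path of \eqref{EqDynkin}. If it visits many small boxes, it collects a mass in each of them, and the total is large because $2a<d$. Let
\[
S_k=\Lambda(x,l_k/30)\setminus\Lambda(x,l_k/60).
\]
Given a path $\gamma$, let $M_k(\gamma)$ be the integral of $\psi^\gamma$ over those points that are connected inside $S_k\cap\{\psi^\gamma>0\}$ to a vertex visited by $\gamma$. It can only increase when $\gamma$ is extended.

\begin{lemma}
\label{LemHeavy}
For every $\eta>0$ there are $p>0$ and $k_0$, depending only on $d$ and $\eta$, with the following property. Let $k\geq k_0$ and let $\Gamma$ be a Brownian path started from $x$ and stopped on $\partial\Lambda(x,l_k/20)$. Then the event
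\[
\mathsf S_k:=\big\{\PP\big(M_k(\Gamma)\geq3b\,l_k^{2a}\,\big|\,\varphi\big)\geq p\big\},
\]
which depends only on $\varphi$ in $S_k$, has probability at least $1-\eta$.
\end{lemma}

\begin{proof}
Let $j$ be a large integer and $t=\lfloor l_k/j\rfloor$. We take $k_0$ such that $t\geq20$. Choose vertices $w_1,\dots,w_r$, with $r$ comparable to $j^d$, such that the boxes $\Lambda(w_i,4t)$ are disjoint and contained in $S_k$. Let $\mathsf V$ be the event that, before being stopped, $\Gamma$ does the following for $i=1,\dots,r$ in this order:
\begin{itemize}
\item it hits $\Lambda(w_i,t)$, at a vertex that we call $v_i$;
\item it runs from there until it hits $\partial\Lambda(v_i,t)$. We call this piece $\Gamma_i$.
\end{itemize}
By the Green's function estimates, each step has conditional probability at least $cj^{-\nu}$. So $\PP(\mathsf V)\geq2p$ for some $p=p(j)>0$.

Say that $i$ is light if $m_{v_i,t}(\psi^{\Gamma_i})\leq\varepsilon t^{2a}$. Conditional on the path before $\Gamma_i$, this has probability at most $C\sqrt\varepsilon$, by \eqref{EqLight}. The probability of completing the steps $i+1,\dots,r$ is a harmonic function of the starting point in $\Lambda^\circ(w_i,4t)$. By Harnack's inequality it depends on the endpoint of $\Gamma_i$ only through a bounded factor. Hence $\PP(i\text{ is light}\,|\,\mathsf V)\leq C\sqrt\varepsilon$, with $C$ independent of $j$. We can thus fix $\varepsilon$, independently of $j$, such that given $\mathsf V$, at least half of the indices are not light with probability at least $1-\eta/2$. In that case
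\[
M_k(\Gamma)\geq\tfrac r2\,\varepsilon t^{2a}\geq c\,\varepsilon\,j^{\nu/2}\,l_k^{2a}.
\]
We fix $j$ so that this exceeds $3b\,l_k^{2a}$. The event $\mathsf V$ is independent of $\varphi$. By Markov's inequality, $\PP(M_k(\Gamma)\geq3b\,l_k^{2a}\,|\,\mathsf V,\varphi)\geq\frac12$ with probability at least $1-\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropUnbalanced}]
We may assume that $n$ is large. Let $J(x)$ be the set of $k\in I$ such that $\Lambda(x,L^j/5)\subseteq Q_j(x)$ for both $j=k$ and $j=k-1$. This holds as soon as, in each coordinate of $[x]$ written in base $L$, the digits of $L^{k-1}$ and $L^{k-2}$ lie in $[L/4,3L/4)$. For $x$ uniform in $Q$ these conditions are independent for $k\in I$, and each has probability $4^{-d}=24\delta$. So $|J(x)|\geq6\delta n$ outside a subset of $Q$ of measure at most $Ce^{-cn}\ell^d$. We fix $x$ with $|J(x)|\geq6\delta n$.

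We realize $|\phi|$ under $\QQ_x$ as $\psi^\gamma$, where $\gamma$ goes from $x$ to $0$. Choose $\eta$ with $2\eta^{\delta/2}\leq e^{-1}$, and let $p$ and $k_0\geq4$ be given by Lemma \ref{LemHeavy}. Let $J'=\{k\in J(x):k\geq k_0\}$, and for $k\in J'$,
\[
\mathsf G_k:=\mathsf A_k\cap\{Y_k\leq b\,l_k^{2a}\}\cap\mathsf S_k,\qquad
\mathsf B_k:=\{M_k(\gamma)\geq3b\,l_k^{2a}\}.
\]
On $\mathsf G_k\cap\mathsf B_k$ the cube $Q_k(x)$ is unbalanced. Indeed, the vertices visited by $\gamma$ belong to $\CC$, so $\mu(Q_{k-1}(x))\geq M_k(\gamma)$. By \eqref{EqOuter} this is at least three times the rest of the mass of $Q_k(x)$. The condition on $q_y$ is given by Lemma \ref{LemSpread}. Thus $N(x)\geq N_2$, where
\[
N_1:=\sum_{k\in J'}1_{\mathsf G_k},\qquad N_2:=\sum_{k\in J'}1_{\mathsf G_k\cap\mathsf B_k}.
\]
By Lemmas \ref{LemFrequent} and \ref{LemOuter}, and by Lemma \ref{LemDecouple} applied to $\varphi$ and the complements of the $\mathsf S_k$, we have $N_1\geq\delta n$ outside an event of probability $Ce^{-n}$.

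Let $\mathcal G_k$ be generated by $\varphi$ and by the part of $\gamma$ after its first visit to $\partial\Lambda(x,l_k/10)$. These $\sigma$-algebras increase as $k$ decreases, and $\mathcal G_k$ determines $\psi^\gamma$ outside $\Lambda(x,l_k/10)$. So $\mathsf G_k\in\mathcal G_k$ and $\mathsf B_k\in\mathcal G_{k-2}$.

Given $\mathcal G_k$, the missing part of $\gamma$ is a Brownian path from $x$, conditioned on its hitting point of $\partial\Lambda(x,l_k/10)$. Stop it on $\partial\Lambda(x,l_k/20)$. By Harnack's inequality its law then has density at least $c$ with respect to that of the path $\Gamma$ of Lemma \ref{LemHeavy}. Hence, on $\mathsf G_k$, the probability of $\mathsf B_k$ given $\mathcal G_k$ is at least $p':=cp$. As $1-(1-e^{-1})p'\leq e^{-p'/2}$, successive conditioning gives
\[
\EE\big[\exp\big(\tfrac{p'}2N_1-N_2\big)\big]\leq1 .
\]
So $\PP(N_1\geq\delta n,\,N_2<\beta n)\leq e^{-\beta n}$ for $\beta=p'\delta/4$. Therefore $\QQ_x(N(x)<\beta n)\leq Ce^{-cn}$.
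\end{proof}

\section{The bound on the chemical distance}
\label{SecChemical}

Each unbalanced cube improves the Cauchy--Schwarz inequality by a constant factor.

\begin{lemma}
\label{LemTree}
In the setting of Section \ref{SecUnbalanced}, with $\lambda=2/\sqrt3$,
\[
\int_{\CC\cap Q}\lambda^{N(x)}\,h_x(y)\sqrt{\phi_x}\,dx\leq\sqrt{\mu(Q)\,q_y(Q)} .
\]
\end{lemma}

\begin{proof}
For a cube $Q'$ let $\Sigma(Q')=\sqrt{\mu(Q')q_y(Q')}$. By the Cauchy--Schwarz inequality, $\int_{\CC\cap Q'}h_x(y)\sqrt{\phi_x}\,dx\leq\Sigma(Q')$, and the sum of $\Sigma$ over the children of $Q'$ is at most $\Sigma(Q')$.

Suppose that $Q'$ is unbalanced and $\Sigma(Q')>0$. One child carries a fraction $\cos^2\theta$ of $\mu(Q')$ and a fraction $\cos^2\theta'$ of $q_y(Q')$, with $0\leq\theta\leq\frac\pi6$ and $\frac\pi3\leq\theta'\leq\frac\pi2$. Grouping the other children together, we see that the sum of $\Sigma$ over the children is at most $\cos(\theta'-\theta)\Sigma(Q')\leq\lambda^{-1}\Sigma(Q')$. The lemma follows by induction on the generation.
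\end{proof}

For $A\subseteq\Zt$ let
\[
\mathcal I(A):=\EE\Big[\phi_0\int_{\CC\cap A}h_x(y)\phi_x\,dx\Big].
\]

\begin{lemma}
\label{LemCube}
There is $\varepsilon\in(0,\frac14)$ with the following property. Let $Q$ be a cube of side $\ell$, at distances $r_0\geq20\ell$ from $0$ and $r_y\geq20\ell$ from $y$. Then
\[
\mathcal I(Q)\leq C\ell^{a+\varepsilon}\Big(\frac\ell{r_0r_y}\Big)^\nu .
\]
If moreover $r_0\leq\ell^2$, one can replace $a+\varepsilon$ by $a-\varepsilon$.
\end{lemma}

\begin{proof}
We first discard the points where $\phi_x>\ell^{2\varepsilon}$. They contribute at most
\[
C\int_QG(x,y)\,G(0,x)\,\QQ_x(\phi_x>\ell^{2\varepsilon})\,dx\leq C(\varepsilon)(r_0r_y)^{-\nu}.
\]
At the other points $\phi_x\leq\ell^\varepsilon\sqrt{\phi_x}$. So it is enough to estimate
\[
\mathcal I':=\EE\Big[\phi_0\int_{\CC\cap Q}h_x(y)\sqrt{\phi_x}\,dx\Big].
\]
By Lemma \ref{LemHadamard} (ii), by Lemma \ref{LemReach} with $s=0$, and by the definition of $\QQ_x$,
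\[
q_y(Q)\leq C\frac{\ell^\nu}{r_y^{2\nu}},\qquad
\EE[\phi_0;\CC\cap Q\neq\emptyset]\leq C\frac{\ell^{\nu/2}}{r_0^\nu},\qquad
\EE[\phi_0\,\mu(Q)]\leq C\frac{\ell^d}{r_0^\nu}.
\]
Two applications of the Cauchy--Schwarz inequality give
\begin{equation}
\label{EqCS}
\mathcal I'\leq\EE\Big[\phi_0\sqrt{q_y(Q)\mu(Q)}\Big]\leq C\frac{\ell^{\nu/2+\nu/4+d/2}}{(r_0r_y)^\nu}=C\ell^a\Big(\frac\ell{r_0r_y}\Big)^\nu .
\end{equation}
This proves the first bound.

Now assume that $r_0\leq\ell^2$, and write $\ell=L^n$. Let $Q^*=\{x\in Q:N(x)<\beta n\}$. By Lemma \ref{LemTree},
\[
\int_{\CC\cap Q}h_x(y)\sqrt{\phi_x}\,dx\leq\sqrt{q_y(Q)}\Big(\lambda^{-\beta n}\sqrt{\mu(Q)}+\sqrt{\mu(Q^*)}\Big).
\]
By Proposition \ref{PropUnbalanced},
\[
\EE[\phi_0\,\mu(Q^*)]=\int_QG(0,x)\,\QQ_x(N(x)<\beta n)\,dx\leq Ce^{-cn}\frac{\ell^d}{r_0^\nu}.
\]
So the bound \eqref{EqCS} on $\mathcal I'$ improves by a factor $\lambda^{-\beta n}+e^{-cn/2}$. This is at most $2\ell^{-2\varepsilon}$ if $\varepsilon$ is small enough.
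\end{proof}

\begin{proposition}
\label{PropChemical}
There is $\kappa\in(0,1)$ such that for all $y\in\Zt$ with $|y|\geq1$,
\[
\QQ_y\big(D(y)>|y|^{a-\kappa}\big)\leq C|y|^{-\kappa}.
\]
\end{proposition}

\begin{proof}
Let $r=|y|$ and let $R\geq r$ be an integer. Consider the maximal cubes among those whose distance to $\{0,y\}$ is at least $20$ times their side. There are boundedly many of them in each generation. They cover all the points at distance at least $21$ from $\{0,y\}$. The remaining points contribute at most $C\int G(0,x)G(x,y)\,dx\leq Cr^{-\nu}$ to $\mathcal I$.

Let $Q$ be one of these cubes, of side $\ell$, that meets $\Lambda(0,R)$. Then $\ell\leq r_0\leq R$. Moreover $r_0r_y\geq c\,\ell r$, since both distances exceed $\ell$ and the larger one exceeds $cr$. If $r_0\leq\ell^2$, Lemma \ref{LemCube} gives $\mathcal I(Q)\leq C\ell^{a-\varepsilon}r^{-\nu}$. Otherwise $\ell\leq\sqrt R$ and $\mathcal I(Q)\leq C\ell^{a+\varepsilon}r^{-\nu}$. Summing over the cubes and applying Proposition \ref{PropMean}, we get
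\[
\QQ_y[D(y)\wedge\rho_R]\leq CR^{a-\varepsilon}.
\]
By Lemma \ref{LemArm}, $\QQ_y(\rho_R<\infty)\leq C(r/R)^{\nu/2}$. Hence
\[
\QQ_y\big(D(y)>r^{a-\kappa}\big)\leq C(r/R)^{\nu/2}+CR^{a-\varepsilon}r^{\kappa-a}.
\]
Since $a<2$ and $\nu\geq1$, it is enough to take $R=\lceil r^{1+\varepsilon/4}\rceil$ and $\kappa=\varepsilon/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmChemical}]
Combine Proposition \ref{PropChemical} with the second inequality in \eqref{EqCompare}, and divide $\kappa$ by $5$.
\end{proof}

\section{Application to the incipient infinite cluster}
\label{SecWalk}

Under $\QQ_w$ the point $w$ is a typical point of the cluster. So Proposition \ref{PropChemical} says that most of the cluster at scale $t$ lies within chemical distance $t^{a-\kappa}$ of the origin. Lemma \ref{LemRoot} lets us transfer this to the IIC.

\begin{proof}[Proof of Theorem \ref{ThmVolume}]
Let $\kappa$ be as in Proposition \ref{PropChemical} and let $t$ be a large power of $2$. The event
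\[
\mathcal B_t:=\{V(t^{a-\kappa})\leq t^{2a-\kappa}\}
\]
is decreasing in $|\phi|$ and depends on the state of finitely many edges. We apply \eqref{EqRoot} to it with $v=0$. We split $m_{0,t}(|\phi|)$ into two parts.

The points $w$ with $D(w)>t^{a-\kappa}$ or $|\phi_w|>t^{\kappa/2}$ contribute to the expectation in \eqref{EqRoot} at most
\[
\int_{\Lambda(0,t)\setminus\Lambda(0,t/2)}G(0,w)\,\QQ_w\big(D(w)>t^{a-\kappa}\text{ or }|\phi_w|>t^{\kappa/2}\big)\,dw\leq Ct^{2-\kappa}.
\]
Each of the other points lies on an edge adjacent to a vertex counted in $V(t^{a-\kappa})$. On $\mathcal B_t$ their mass is thus at most $2d\,t^{2a-\kappa/2}$, and it vanishes outside $\Arm(0,t/2)$. By Lemma \ref{LemArm} they contribute at most $Ct^{2-\kappa/2}$.

So $\PP(\psi^\Gamma\in\mathcal B_t)\leq Ct^{-\kappa/4}$, where $\Gamma$ is a Brownian path from $0$ stopped on $\partial\Lambda(0,t)$.

Let $y$ be a vertex with $|y|\geq4t$, and stop on $\partial\Lambda(0,t)$ the path of \eqref{EqDynkin} from $0$ to $y$. Its law has density $G(z,y)/G(0,y)\leq C$ with respect to that of $\Gamma$, where $z$ is the endpoint. Since $\mathcal B_t$ is decreasing, $\QQ_y(\mathcal B_t)\leq Ct^{-\kappa/4}$. By \eqref{EqCompare},
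\[
\PP(\mathcal B_t\,|\,0\leftrightarrow y)\leq Ct^{-\kappa/20}.
\]
Letting $y\to\infty$, we get the same bound for the IIC. By the Borel--Cantelli lemma, almost surely $V(t^{a-\kappa})>t^{2a-\kappa}$ for all large powers $t$ of $2$. As $V$ is non-decreasing and $(2a-\kappa)/(a-\kappa)>2$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmAO}]
Fix a realization of the IIC. We use the classical bound of the heat kernel by the volume growth (see \cite{BCG}), and recall its proof. Let
\[
f(x)=\frac{p_{2n}(0,x)+p_{2n+1}(0,x)}{\deg(x)}.
\]
The graph is bipartite, so $f(0)=p_{2n}(0,0)/\deg(0)$. Let $\varsigma$ be the spectral measure on $[-1,1]$ defined by $\int\xi^j\,d\varsigma(\xi)=p_j(0,0)/\deg(0)$. The Dirichlet energy of $f$ is
\[
\sum_{\{x,x'\}\text{ open}}(f(x)-f(x'))^2=\int(1-\xi)(1+\xi)^2\xi^{4n}\,d\varsigma(\xi)\leq\frac2n\int\xi^{2n}\,d\varsigma(\xi)=\frac{2f(0)}n .
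\]
Since $\sum_xf(x)\leq2$, for every $s>0$ there is a vertex $x$ with $D(x)\leq s$ and $f(x)\leq2/V(s)$. Applying the Cauchy--Schwarz inequality along a geodesic from $0$ to $x$, we get
\[
f(0)\leq\frac2{V(s)}+\sqrt{\frac{2sf(0)}n},\qquad\text{hence}\qquad f(0)\leq\frac4{V(s)}+\frac{2s}n .
\]
Take $\kappa$ as in Theorem \ref{ThmVolume} and $s=n^{1/(3+\kappa)}$. Almost surely, for $n$ large enough,
\[
p_{2n}(0,0)\leq12d\,n^{-\frac{2+\kappa}{3+\kappa}},
\]
and $\frac{2+\kappa}{3+\kappa}>\frac23$.
\end{proof}

\end{document}
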